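\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\title{Limit Shapes of the Stochastic Higher Spin Six Vertex Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the limit shapes of the stochastic higher spin six vertex model on a cylinder with free upper boundary are entropy solutions of a Burgers type equation. The spins and the initial conditions are arbitrary, and the non-attractive range $-1<q<0$ is included. For $q\ge0$ and bounded initial density, the height function on a cylinder of circumference $N$ stays within $O(N^{1/3}\log^{2/3}N)$ of the limit shape. For $q<0$ we obtain the exponent $1/3$ under two additional assumptions.
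\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The stochastic 6-vertex model \cite{GS} is an ensemble of up-right lattice paths in which each edge carries at most one path and each row is produced from the previous one by a Markov step. Fusion and analytic continuation extend it to the four parameter family of stochastic higher spin models \cite{CP,BP}, whose edges may carry several paths, or arbitrarily many. This family contains the discrete time $q$-boson processes and the $q$-Hahn process \cite{P}.

Starting from a conjectural variational principle, Reshetikhin and Sridhar \cite{RS} derived a Burgers type equation for the limit shapes of the stochastic 6-vertex model on a cylinder. They expected a similar result for higher spins. Aggarwal \cite{A} proved the 6-vertex statement for arbitrary initial conditions, without a rate. His proof, like the hydrodynamic theorems of \cite{Rez,BGRS}, uses \emph{attractiveness}, that is, the existence of an order preserving coupling. Fluctuations of order $N^{1/3}$ in the 6-vertex model were identified for step initial conditions in \cite{BCG}, and for initial conditions that converge in the KPZ scaling in \cite{ACH}. For higher spins, the published limit shapes known to us concern step type and stationary boundary conditions, see for example \cite{Bo,IMS}.

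Here we prove the statement expected in \cite{RS}. Theorem \ref{thm:shape} gives the limit shape for all spins, finite or infinite, and all initial conditions. It covers negative values of the parameter $q$, for which the model is not attractive, and it remains valid after shocks form. Theorem \ref{thm:rate} bounds the error when the initial density is bounded. For $q\ge0$ the error in the height is $O(N^{1/3}\log^{2/3}N)$, and the exponent $1/3$ cannot be lowered. For $q<0$ it is $O(N^{1/3}\log^{8/3}N)$, provided that the density is bounded below and the vertical spin parameter satisfies $b>-1$.

Our main tool is a self-duality whose duality function $D(H,G)$ is a $q$-deformation of the indicator that the height function $H$ lies above $G$. It replaces the variational coupling of \cite{Se}. A duality function of this form for the $q$-Hahn process appears in \cite[Theorem 4.11]{FKZ}, and related ones appear in \cite{CFG,KZ}. For $q<0$ the function $D$ can be exponentially large when $H$ and $G$ touch often. We control the number of contacts by a deformation $D_\gamma$, modelled on the spin $q$-Whittaker weights of \cite{BW}. The exponential tilting of stationary measures that we use goes back to \cite{Ra,EJS}, and was applied to the 6-vertex model in \cite{LS}. Section \ref{sec:entropy} adapts the one block estimate of \cite{GPV}.

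One case remains open. If $q<0$, and either $b\le-1$ or the density is not bounded below, we prove the $N^{1/3}$ estimate only for deviations below the limit shape. For deviations above it we prove $o(N)$.

Section 1 defines the model and the limit shape equation. Section 2 proves the duality. The main theorems are stated and proved in Section 3, and Section 4 gives examples. Appendix A compares the cylinder with the line, and Appendix B proves that the flux is strictly concave.

\section{The Higher Spin Six Vertex Model}

\subsection{The Model on the Cylinder}

\subsubsection{Boltzmann Weights}
Put $(x)_n=\prod_{k=0}^{n-1}(1-xq^k)$ and $[x]_n=\prod_{k=0}^{n-1}(1-xq^{-k})$. Define
\[
w_{a,b}(n)=\frac1{(q)_n}\prod_{k=0}^{n-1}(a-bq^k),\qquad
W_{a,b}(z)=\sum_{n\ge0}w_{a,b}(n)z^n=\frac{(bz)_\infty}{(az)_\infty},
\]
with $w_{a,b}(n)=0$ for $n<0$. The last equality is the $q$-binomial theorem. It gives the convolution rule $w_{a,b}*w_{b,c}=w_{a,c}$.

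Columns carry parameters $(a,b)$ and rows carry $(c,d)$. At a vertex, $i$ paths enter from below and $j$ from the left, while $i'$ leave upwards and $j'$ to the right, with $i+j=i'+j'$. The weight of the vertex is
\begin{equation}\label{eq:L}
L(i,j;i',j')=\sum_{s=0}^{j}\frac{w_{c,b}(j-s)\,w_{b,d}(s)}{w_{c,d}(j)}\cdot
\frac{w_{a,c}(i+s-j')\,w_{c,d}(j')}{w_{a,d}(i+s)}.
\end{equation}
These are the weights of \cite{CP}, with $(\nu,\alpha,\beta)=(b,-d,-c)/a$, written in the single sum form of \cite{BM}. They sum to $1$ over $(i',j')$ by the convolution rule.

Let $I$ and $J$, possibly infinite, be the suprema of the supports of $w_{a,b}$ and $w_{c,d}$. Vertical edges carry at most $I$ paths and horizontal edges at most $J$. The spins are $I/2$ and $J/2$. For $c=dq$ we have $J=1$ and
\begin{equation}\label{eq:J1}
L(i,0;i-1,1)=\frac{-d(1-q^i)}{a-d},\qquad L(i,1;i+1,0)=\frac{a-bq^i}{a-d}.
\end{equation}

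Throughout the paper the parameters are fixed in one of two ranges.
\begin{itemize}
\item[(F)] \emph{Finite spins.} Here $0<q<1$, $a=bq^I$, $c=dq^J$ and $dq^{J-1}<b<0$, with integers $I,J\ge1$.
\item[(U)] \emph{Unbounded vertical occupation.} Here $-1<q<1$, $a=1$, $d<c$, and $b,c,d,bq,cq,dq$ are all less than $1$. We require that $w_{c,d}\ge0$ and that the weights with $j\le J$ are nonnegative. Then $I=\infty$, and $J$ may be finite or infinite.
\end{itemize}
These ranges contain the nontrivial nonnegative weights in all four cases of \cite[Proposition 2.3]{CP}. The case $q>1$ there becomes (F) when paths and holes are exchanged, which inverts $q,a,b,c,d$. The $q$-Hahn process is (U) with $d=b$.

\subsubsection{Boundary Conditions and the Height Function}
Take columns indexed by $\Z/N\Z$ and $\lfloor TN\rfloor$ rows. We fix the paths entering at the bottom and leave the top free. The probability of a configuration is proportional to the product of its vertex weights.

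The height $H_t(x)\in\Z$ lives on the face above row $t$ between columns $x$ and $x+1$. The vertical edge above the vertex $(x,t)$ carries $H_t(x-1)-H_t(x)$ paths, and the horizontal edge to its right carries $H_t(x)-H_{t-1}(x)$ paths. Thus $H$ is nonincreasing in $x\in\Z$ and nondecreasing in $t$. Its \emph{monodromy} $H_t(x)-H_t(x+N)$ is the number of paths.

We also use the model on the line. A \emph{profile} is a nonincreasing function $\Z\to\Z$ with finitely many steps, each of size at most $I$. It evolves by sampling the vertices of each row from left to right with probabilities \eqref{eq:L}, with no path entering from $-\infty$.

Below, $C$ and $\kappa$ denote large and small positive constants that do not depend on $N$ or on the initial condition. The next lemma is proved in Appendix A.

\begin{lemma}\label{lem:local}
\textup{(i)} Uniformly in the inputs of a vertex, $\PP(j'\ge m)\le Ce^{-\kappa m}$.

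\textup{(ii)} Take two copies of the model on the columns $x\ge1$, with the same inputs at the bottom and arbitrary inputs on the left. They can be coupled to agree in the first $t$ rows to the right of column $m$, with probability at least $1-C^te^{-\kappa m}$.

\textup{(iii)} There is $\epsilon>0$ such that the following holds up to an error $Ce^{-\kappa N}$ in total variation. The rows of the cylinder form a Markov chain. For $t\le\epsilon N$ and $N/8\le x\le N/2$, its height $H_t(x)$ equals that of the line model started from the paths in columns $1,\dots,\lfloor N/2\rfloor$.
\end{lemma}

\subsection{The Thermodynamic Limit}

\subsubsection{Stationary Measures and the Flux}
Let $z>0$, with $z<1$ in the range (U). Set
\[
\pi_z(i)=\frac{w_{a,b}(i)z^i}{W_{a,b}(z)},\qquad \pi'_z(j)=\frac{w_{c,d}(j)z^j}{W_{c,d}(z)}.
\]
Applying the convolution rule twice to \eqref{eq:L} gives
\[
\sum_{i,j}w_{a,b}(i)w_{c,d}(j)L(i,j;i',j')=w_{a,b}(i')w_{c,d}(j').
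\]
So if the inputs of a rectangle are independent, with laws $\pi_z$ at the bottom and $\pi'_z$ on the left, then its outputs are independent with the same laws (compare \cite{IMS}). The two means define the density and the flux:
\[
\rho=z\partial_z\log W_{a,b}(z)\in(0,I),\qquad F(\rho)=z\partial_z\log W_{c,d}(z).
\]
The following is proved in Appendix B.

\begin{lemma}\label{lem:flux}
For every finite $K\le I$, the function $F$ is smooth on $[0,K]$, with $F(0)=0$, $F'>0$ and $F''<0$.
\end{lemma}

\subsubsection{The Limit Shape Equation}
The entropy solution of
\begin{equation}\label{eq:burgers}
\partial_t\rho+\partial_xF(\rho)=0
\end{equation}
is $\rho=-\partial_xu$, where $u$ is obtained from its nonincreasing initial value $u_0$ by the Hopf--Lax formula
\begin{equation}\label{eq:HL}
u(x,t)=\inf_y\Big\{u_0(y)+t\,\ell\Big(\frac{x-y}t\Big)\Big\},\qquad
\ell(v)=\sup_{0\le\rho<I}\big(F(\rho)-v\rho\big).
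\end{equation}
The maps $u_0\mapsto u(\cdot,t)$ form an order preserving semigroup. Let $\ell_K$ be defined like $\ell$, with the supremum over $[0,K]$. If $0\le K_0\le-u_0'\le K\le I$, then the same bounds hold for $u(\cdot,t)$. In that case the infimum is attained with $(x-y)/t\in[F'(K),F'(K_0)]$, and it does not change when $\ell$ is replaced by $\ell_K$.

\section{The Stochastic Weights and Duality}

\subsection{Identities at One Vertex}
We use one known identity \cite[Proposition 1.2]{C}: the rational function
\begin{equation}\label{eq:sym}
\sum_{k=0}^n\frac{w_{a,c}(n-k)\,w_{c,d}(k)}{w_{a,d}(n)}\,q^{mk}
\end{equation}
of $q,a,c,d$ is symmetric in the nonnegative integers $m$ and $n$.

In this subsection the parameters are generic, and $\E$ denotes summation against $L(i,j;\cdot,\cdot)$. Let $Z_1,Z_2,Z_3,Z$ be the values of $q^H$ to the south-east, south-west, north-west and north-east of the vertex. Thus $Z_2=q^iZ_1$, $Z_3=q^{i+j}Z_1$ and $Z=q^{j'}Z_1$. Write
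\[
\mathbf w(p,r,s)=w_{a,c}(p)\,w_{c,b}(r)\,w_{b,d}(s).
\]
Apply \eqref{eq:sym} first to the sum over $j'$ in \eqref{eq:L}, and then to the sum over $s$. This gives
\begin{equation}\label{eq:mom}
w_{a,d}(m)\,\E Z^m=\sum_{p+r+s=m}\mathbf w(p,r,s)\,Z_1^pZ_2^rZ_3^s,
\end{equation}
or equivalently
\begin{equation}\label{eq:gf}
\E\, W_{a,d}(\tau Z)=W_{a,c}(\tau Z_1)\,W_{c,b}(\tau Z_2)\,W_{b,d}(\tau Z_3).
\end{equation}

By \eqref{eq:gf} used twice, a vertex with row parameters $(c,e)$ placed under one with parameters $(e,d)$ acts on total occupation numbers as $L$. This is fusion. In the range (F) it expresses $L$ through $J$ vertices of the form \eqref{eq:J1}. Hence these weights are nonnegative and preserve the bounds $i\le I$, $j\le J$.

For a further parameter $\gamma$, define
\[
\Phi^{a,b}_n(\tau)=W_{a\gamma,q}(\tau q^{-n})\,W_{q,b\gamma}(\tau)
=[\tau]_n\frac{(b\gamma\tau)_\infty}{(a\gamma\tau q^{-n})_\infty}.
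\]
These functions concatenate:
\begin{equation}\label{eq:cat}
\Phi^{c,b}_r(\tau)\,\Phi^{a,c}_p(\tau q^{-r})=\Phi^{a,b}_{p+r}(\tau).
\end{equation}

\begin{lemma}\label{lem:vertex}
For every $n\ge0$,
\[
w_{a,d}(n)\,\E\,\Phi^{a,d}_n(\tau Z)=\sum_{p+r+s=n}\mathbf w(p,r,s)\,
\Phi^{a,c}_p(\tau Z_1)\,\Phi^{c,b}_r(\tau q^{-p}Z_2)\,\Phi^{b,d}_s(\tau q^{-p-r}Z_3).
\]
\end{lemma}

\begin{proof}
We may assume $\gamma\ne0$. Let $f^{a,b}(n,m)$ be the coefficient of $\tau^m$ in $\Phi^{a,b}_n$. By \eqref{eq:sym} with parameters $(a\gamma,q,b\gamma)$, the product $\gamma^nw_{a,b}(n)f^{a,b}(n,m)$ is symmetric in $n$ and $m$.

We compare the coefficients of $\tau^mZ_1^{p'}Z_2^{r'}Z_3^{s'}$, where $m=p'+r'+s'$. On the left, \eqref{eq:mom} and the symmetry give $\gamma^{m-n}\mathbf w(p',r',s')f^{a,d}(m,n)$. On the right, the symmetry applied to each of the three factors gives $\gamma^{m-n}\mathbf w(p',r',s')$ times the coefficient of $\sigma^n$ in
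\[
\Phi^{a,c}_{p'}(\sigma q^{-r'-s'})\,\Phi^{c,b}_{r'}(\sigma q^{-s'})\,\Phi^{b,d}_{s'}(\sigma).
\]
By \eqref{eq:cat} this product is $\Phi^{a,d}_m(\sigma)$, so the coefficients agree.
\end{proof}

\subsection{The Duality}
The \emph{dual model} is the mirror image of the line model, so its paths go up and to the left. Let $G(x)$ be the number of dual paths in columns $\ge x$. For a profile $H\ge0$ put
\[
n_x=G(x)-G(x+1),\qquad k_x=H(x)-G(x),\qquad
D(H,G)=\prod_{x}\big[q^{k_x+n_x}\big]_{n_x}.
\]
We call $k_x$ the \emph{gap} at $x$. If some gap is negative, then at the last such site $k_x+n_x\ge0$, and the corresponding factor vanishes. Therefore
\begin{equation}\label{eq:D}
D(H,G)=\one_{H\ge G}\,\exp O\Big(\sum_{x:\,n_x>0}|q|^{k_x}\Big),
\qquad\text{and }D\le1\text{ if }q\ge0.
\end{equation}
For $q=0$ we take the limiting value $D=\one_{H\ge G}$. Given $M\ge1$, we also set
\[
D_\gamma(H,G)=D(H,G)\prod_{x=1}^M\frac{(b\gamma q^{k_x+n_x})_\infty}{(a\gamma q^{k_x})_\infty},
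\]
with $D_\gamma=0$ whenever $D=0$.

\begin{proposition}\label{prop:dual}
Let $H_t$ and $G_t$ be the model and the dual model started from $H\ge0$ and $G$.

\textup{(a)} $\E D(H_t,G)=\E D(H,G_t)$.

\textup{(b)} In the range \textup{(U)}, let $|b|<1$ and $|\gamma|\le\frac12$. Suppose that $H$ is constant on $x\le0$ and that $G=0$ on $x>M$. If $H(M)\ge P$ and $H(0)\ge G(-\infty)+P$ for some $P\ge C$, then
\[
\E D_\gamma(H_t,G)=e^{O(t|q|^P)}\,\E D_\gamma(H,G_t).
\]
\end{proposition}

\begin{proof}
In (a) we may also assume that $H$ is constant on $x\le0$ and $G=0$ on $x>M$. Both dynamics preserve all the hypotheses, and $D_\gamma\ge0$, so it suffices to treat one row. We first take generic parameters.

Put $Z_x=q^{H(x)}$ and $\tau_x=q^{-G(x+1)}$, and use primes for values after the row. With $n_-=G(-\infty)-G(1)$,
\[
D_\gamma(H',G)=[\tau_0Z_0]_{n_-}\prod_{x=1}^M\Phi^{a,b}_{n_x}(\tau_xZ'_x).
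\]
We average over the vertices $x=M,\dots,1$ in this order, each conditionally on those to its left. On reaching column $x$ we carry an extra factor
\begin{equation}\label{eq:carry}
\Phi^{c,b}_r(\tau'_xZ_x)\,\Phi^{b,d}_s(\tau'_xq^{-r}Z'_x),\qquad \tau'_x=\tau_xq^{r+s}.
\end{equation}
At $x=M$ we insert this factor by hand, with $r=s=0$.

By \eqref{eq:cat}, the second half of \eqref{eq:carry} combines with $\Phi^{a,b}_{n_x}(\tau_xZ'_x)$ into $\Phi^{a,d}_{n_x+s}(\tau'_xq^{-r}Z'_x)$. Lemma \ref{lem:vertex} turns the average of this function into a sum over $p+\tilde r+\tilde s=n_x+s$. The first factor of the summand combines with the first half of \eqref{eq:carry} into $\Phi^{a,b}_{p+r}(\tau'_xZ_x)$. The other two factors are \eqref{eq:carry} for column $x-1$, with indices $\tilde r,\tilde s$.

Write $j=r+s$ and $\tilde\jmath=\tilde r+\tilde s$. The coefficient of the summand is
\[
\frac{w_{a,c}(p)\,w_{c,d}(\tilde\jmath)}{w_{a,d}(n_x+s)}\cdot
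\frac{w_{c,b}(\tilde r)\,w_{b,d}(\tilde s)}{w_{c,d}(\tilde\jmath)}.
\]
Group the first fraction with the second fraction of column $x+1$, and sum over $s$ with $j,\tilde\jmath$ fixed. By \eqref{eq:L} the result is $L(n_x,j;p+r,\tilde\jmath)$, the weight of the dual vertex. At column $0$ we have $Z'_0=Z_0$. The remaining sum over $r+s=j$ equals $\Phi^{c,d}_j(\tau'_0Z_0)$, by Lemma \ref{lem:vertex} for an empty vertex with $a=c$. Altogether,
\[
\E\big[W_{c,b}(\gamma Z_M)W_{b,d}(\gamma Z'_M)\,D_\gamma(H',G)\big]
=\E\Big[\frac{(d\gamma\tau'_0Z_0)_\infty}{(c\gamma\tau_0Z_0)_\infty}\,D_\gamma(H,G')\Big].
\]

Both sides are finite sums. The weights are determined by the moments \eqref{eq:mom}, so they have no poles at $c=dq^J$ or $a=bq^I$ while $q$ and $a/d$ stay generic. After these specializations the terms that leave the state space vanish. The other terms are continuous in the remaining parameters, so the identity holds in (F) and (U). The boundary factors equal $1$ for $\gamma=0$, and they are $e^{O(|q|^P)}$ under the hypotheses of (b).
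\end{proof}

\section{Limit Shapes for the Stochastic Higher Spin Model}

Both theorems concern the cylinder, with any parameters in (F) or (U). The function $u$ is always given by \eqref{eq:HL}.

\begin{theorem}\label{thm:shape}
Let $u_0:\R\to\R$ be nonincreasing, and suppose that $N^{-1}H_0(\lfloor Nx\rfloor)\to u_0(x)$ at its continuity points. For every $\varepsilon>0$, with probability tending to $1$,
\[
u(x+\varepsilon,t)-\varepsilon\le N^{-1}H_{Nt}(Nx)\le u(x-\varepsilon,t)+\varepsilon
\]
for all $(x,t)\in N^{-1}\Z^2\cap([0,1]\times[0,T])$. In particular the convergence is uniform if $u_0$ is continuous.
\end{theorem}

In the next theorem $u$ is measured in lattice units.

\begin{theorem}\label{thm:rate}
Fix $A,T>0$ and a finite $K\le I$. There is $C$ such that the following holds for $N\ge C$. Let $u_0$ be nonincreasing and $K$-Lipschitz, with the same monodromy as $H_0$. Then, with probability at least $1-N^{-A}$, for all $x$ and all $t\le TN$:
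\begin{itemize}
\item[(a)] if $H_0\ge u_0$, then $H_t(x)\ge u(x,t)-CN^{1/3}\log^{2/3}N$;
\item[(b)] if $q\ge0$ and $H_0\le u_0$, then $H_t(x)\le u(x,t)+CN^{1/3}\log^{2/3}N$;
\item[(c)] if $q<0$, $b>-1$, $u_0'\le-1/K$ and $|H_0-u_0|\le E$, then
\[
|H_t(x)-u(x,t)|\le C\big(E+N^{1/3}\log^{8/3}N\big).
\]
\end{itemize}
\end{theorem}

In the range (F), parts (a) and (b) apply to every initial condition, with $K=I$ and $u_0$ the linear interpolation of $H_0$.

We say that an event is \emph{likely} if it has probability at least $1-N^{-A}$, where $A$ can be made as large as we wish by increasing the constants. An intersection of polynomially many likely events is likely. We put $n=N^2$ and $P=\lceil C\log N\rceil$ with $C$ large. By \eqref{eq:D}, $D\ge1-N^{-A}$ if there are at most $n$ dual paths and every gap is at least $P$.

\subsection{Step Initial Conditions}
Let $S_t$ be the line model started from $n$ paths packed as densely as possible in the columns $\le0$. Thus $S_0(y)=0$ for $y\ge0$, and $S_0(y)=\min(n,I|y|)$ for $y<0$. The dual model started from $n$ paths packed in the columns $\ge x$ is then
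\begin{equation}\label{eq:mirror}
G_t(x-y)=n-S_t(y).
\end{equation}
For $\omega\ge\log N$ and $C\omega\le t\le N$ put
\[
\lambda=(\omega/t)^{1/3},\qquad \Delta=\lambda^2t=\omega/\lambda=t^{1/3}\omega^{2/3}.
\]
The lower bound on $t$ makes $\lambda$ as small as we need.

\begin{proposition}\label{prop:step}
Let $K\le I$ be finite and $\rho\in[0,K]$. Each of the following has probability at least $1-e^{-\omega}$.

\textup{(a)} $S_t(y)\ge t\ell_K(y/t)-C\Delta$ for all $y\ge0$.

\textup{(b)} $S_t(y)\le tF(\rho)-\rho y+C\Delta$ for some $y$ with $|y-tF'(\rho)|\le C\lambda t$.
\end{proposition}

\begin{proof}
Write $S=S_t$. Let $B(y)=\xi_1+\dots+\xi_y$ be a random walk with steps of law $\pi_z$, independent of $S$. Let $R$ be a sum of $t$ independent variables of law $\pi'_z$. Put
\[
X=\min_{y\ge0}\big(B(y)+S(y)\big).
\]
We apply the duality to \eqref{eq:mirror} with $x=0$ and to $H_0(-y)=k+B(\max(y,0))$, where $k\ge0$. To do so we cut $B$ off far to the left and then remove the cutoff. By stationarity and Lemma \ref{lem:local}(ii), the law of $H_t(0)$ converges to that of $k+R$. The smallest gap between $H_0$ and $G_t$ is $k+X-n$. With $m=n-k$, the duality and \eqref{eq:D} give
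\begin{align}
\PP(X\ge m+P)&\le C\,\PP(R\ge m)&&\text{for all }q,\label{eq:s1}\\
\PP(X<m)&\le Cn\,\E e^{-\lambda(R-m)}&&\text{for }q\ge0,\label{eq:s2}\\
\E D(H_0,G_t)&=\E\,[q^{k+R}]_n&&\text{in (U)}.\label{eq:s3}
\end{align}

\emph{Part (a).} Given $\bar\rho\in[N^{-2},K)$, choose $z$ so that $\E e^{-\lambda\xi_1}=e^{-\lambda\bar\rho}$. Then $\bar\rho$ is the average of the densities of $\pi_{ze^{-\theta}}$ over $0\le\theta\le\lambda$. These densities are $\bar\rho+O(\lambda)$, so Taylor expansion of $F$ gives
\[
\E e^{-\lambda R}\le e^{-\lambda tF(\bar\rho)+C\omega}.
\]
We claim that, for integers $0\le y,\sigma\le CN$,
\begin{equation}\label{eq:tail}
\PP(S(y)\le\sigma)\le N^Ce^{\lambda(\sigma+\bar\rho y)}\,\E e^{-\lambda R}.
\end{equation}
Part (a) follows by a union bound over $y\le tF'(0)$ and $\bar\rho\in N^{-2}\Z$. For larger $y$ it is trivial, since $\ell_K(y/t)=0$.

Let $q\ge0$. For $\beta\le2\E B(y)$ we have
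\[
\PP(S(y)\le\sigma)\,\PP(B(y)=\beta)\le\PP(X<\sigma+\beta+1).
\]
Apply \eqref{eq:s2}, multiply by $e^{-\lambda\beta}$ and sum over these $\beta$. They contribute at least half of $\E e^{-\lambda B(y)}=e^{-\lambda\bar\rho y}$, so \eqref{eq:tail} follows.

Let $q<0$. For $(e,f)=(a,b)$ or $(c,d)$, let $\pi$ be $\pi_z$ or $\pi'_z$ respectively. A \emph{service of type $(e,f)$} removes $\xi\le Q$ customers from a queue of length $Q$ with probability
\begin{equation}\label{eq:serve}
p(\xi|Q)=\frac{w_{1,ez}(Q-\xi)\,w_{ez,fz}(\xi)}{w_{1,fz}(Q)}=\pi(\xi)\,e^{O(|q|^{Q-\xi})}.
\end{equation}
Lemma \ref{lem:vertex} with $\gamma=0$, parameters $(1,fz,ez,fz)$, $j=0$ and $i\to\infty$ reads
\[
\sum_\xi\pi(\xi)\,[\tau q^\xi]_Q=\sum_\xi p(\xi|Q)\,[\tau]_{Q-\xi}.
\]
Given $S$, run a queue through the sites $\dots,-2,-1,0$. The dual paths at each site join it, and one service of type $(a,b)$ takes place between consecutive sites. Let $Y$ be the total number served.

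Since $[\tau]_m[\tau q^{-m}]_Q=[\tau]_{m+Q}$, averaging over $\dots,\xi_2,\xi_1$ in turn shows that the left side of \eqref{eq:s3} is $\E[q^k]_{n-Y}$. In the same way the right side is $\E[q^k]_{n-Y'}$, where $Y'$ is the number removed by $t$ services of type $(c,d)$ from a queue of length $n$. The polynomials $[\tau]_Q$ are linearly independent, so $Y$ and $Y'$ have the same law. Using \eqref{eq:serve} on the event $Y'\le n/2$, we get
\begin{equation}\label{eq:Y}
\E e^{-\lambda Y}\le2\,\E e^{-\lambda R}+e^{-\lambda n/2}\le3\,\E e^{-\lambda R}.
\end{equation}

Now let $y_*$ minimize $S(y)+\bar\rho y$ over $y\ge0$. Then $y_*\le N^4$. At most $S(y_*)$ customers are served before the queue reaches $-y_*$. There remain $y_*$ services. Before the $l$-th of them, $S(y_*-l)-S(y_*)\ge\bar\rho l$ further customers have joined.

Require the first $l_0=\min(y_*,\lceil(P+1)/\bar\rho\rceil)$ of these services to remove nobody. This has probability at least $N^{-C}$, because $p(0|Q)=(z)_Q/(bz)_Q\ge e^{-C\bar\rho}$. For the later services, require all partial sums of $\xi-\bar\rho$ to stay below $1$. The queue then has length at least $P$ after each of them. By \eqref{eq:serve}, up to a total factor $2$ we may treat them as independent with law $\pi_z$. Under the tilted law $\pi_z(\xi)e^{-\lambda(\xi-\bar\rho)}$, the process $\exp(\lambda\sum(\xi-\bar\rho))$ is a martingale. So the second requirement has tilted probability at least $1-e^{-\lambda}$. Hence
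\[
\E[e^{-\lambda Y}\mid S]\ge N^{-C}e^{-\lambda(S(y_*)+\bar\rho y_*)}.
\]
Together with \eqref{eq:Y} and Markov's inequality, this proves \eqref{eq:tail}.

\emph{Part (b).} Changing $\rho$ by $O(\lambda)$ only changes the constants in the statement. We may therefore assume $C\lambda\le\rho\le K-C\lambda$. Choose $z$ with density $\rho$, and put $y_0=\lfloor tF'(\rho)\rfloor$ and $\sigma=tF(\rho)-\rho y_0$. Consider the events
\begin{align*}
\mathcal S&=\{S(y)+\rho(y-y_0)\ge\sigma+C_1\Delta+C_0\lambda|y-y_0|\ \text{ for all }y\ge0\},\\
\mathcal B&=\{B(y)-B(y_0)\ge\rho(y-y_0)-C_0\lambda|y-y_0|-2/\lambda\ \text{ for all }y\ge0\}\\
&\qquad\cap\{B(y_0)\le Ct\}.
\end{align*}
Tilt the law of $B$ by $e^{\lambda B(y_0)}$. The steps remain independent, and each satisfies $\E e^{\pm\lambda(\xi-\rho)}\le e^{C_0\lambda^2}$ for a suitable $C_0$. The maximal inequality for exponential supermartingales, applied on each side of $y_0$, shows that $\mathcal B$ has tilted probability at least $1-2e^{-2}-\frac1{10}>\frac12$.

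On $\mathcal S\cap\mathcal B\cap\{B(y_0)=\beta\}$ we have $X\ge\beta+\sigma+C_1\Delta-2/\lambda$. By \eqref{eq:s1},
\[
\PP(\mathcal S)\,\PP(\mathcal B,\,B(y_0)=\beta)\le N^Ce^{-\lambda(\beta+\sigma)-C_1\omega}\,\E e^{\lambda R}.
\]
Multiply by $e^{\lambda\beta}$ and sum over $\beta\le Ct$. If $\rho_\theta$ is the density of $\pi_{ze^\theta}$, concavity of $F$ gives
\[
\log\frac{\E e^{\lambda R}}{\E e^{\lambda B(y_0)}}
=\int_0^\lambda\big(tF(\rho_\theta)-y_0\rho_\theta\big)\,d\theta\le\lambda\sigma+C.
\]
Therefore $\PP(\mathcal S)\le N^Ce^{-C_1\omega}\le e^{-2\omega}$ for large $C_1$. Outside $\mathcal S$, some $y\ge0$ satisfies
\[
S(y)+\rho y\le tF(\rho)+C_1\Delta+C_0\lambda|y-y_0|.
\]
On the other hand, use part (a) with $2\omega$ in place of $\omega$, and insert the densities $\rho\pm2C_0\lambda$ in the definition of $\ell_K$. This gives
\[
S(y)+\rho y\ge tF(\rho)-C\Delta+2C_0\lambda|y-y_0|.
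\]
Thus $\lambda|y-y_0|\le C\Delta$, and (b) follows.
\end{proof}

\subsection{The Lower Bound}

\begin{proposition}\label{prop:lower}
For any profile $H_0$, any $x$ and any $1\le t\le N$, it is likely that
\[
H_t(x)\ge\min_{y\ge0}\big\{H_0(x-y)+t\ell_K(y/t)\big\}-CN^{1/3}\log^{2/3}N.
\]
\end{proposition}

\begin{proof}
Take $\omega=C\log N$. The minimum is at most $H_0(x)+Ct$, so the claim is trivial for $t\le C\omega$. Paths to the right of $x$ do not affect $H_t(x)$, and we remove them. Add an integer to $H_0$ so that the minimum is $n+C_1\Delta+O(1)$, with $C_1$ large. Then $H_0\ge n-Ct\ge P$.

Take $G$ as in \eqref{eq:mirror}. By Proposition \ref{prop:step}(a), it is likely that all gaps between $H_0$ and $G_t$ are at least $2P$. Since $D\ge0$, the duality gives
\begin{equation}\label{eq:near1}
\E D(H_t-k,G_0)\ge1-2N^{-A}\qquad(0\le k\le P).
\end{equation}
Put $V=H_t(x)-n$. If $q\ge0$, then $D(H_t,G_0)\le\one_{V\ge0}$, and we are done.

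If $q<0$, then $D(H_t-k,G_0)=(1+O(|q|^n))\,\phi(V-k)$, where $\phi(m)=\one_{m\ge0}(q^{m+1})_\infty$. Define $\vartheta_k$ by
\[
\sum_{k\ge0}\vartheta_kz^k=\prod_{l=1,3,5,\dots}\frac{1-q^lz}{1-q^l}.
\]
Because $q<0$, this is a probability distribution with an exponential tail. From $\sum_m\phi(m)z^m=(q)_\infty/(z)_\infty$ we obtain
\[
\sum_k\vartheta_k\,\phi(V-k)=\one_{V\ge0}\prod_{l>V}(1-q^{2l})\le\one_{V\ge0}.
\]
Averaging \eqref{eq:near1} with the weights $\vartheta_k$ shows that $V\ge0$ is likely.
\end{proof}

\subsection{The Upper Bound}
In this subsection we put $K'=\min(K+1,I)$ and consider two cases:
\[
q\ge0,\quad\delta=0,\quad\omega=C\log N;\qquad\qquad
q<0,\quad|b|<1,\quad\delta=\frac1{4K},\quad\omega=C\log^4N.
\]
We first transfer Proposition \ref{prop:step}(b) to arbitrary initial conditions.

\begin{lemma}\label{lem:move}
Let $H$ be a profile with at most $KN$ paths, constant on $x\le0$. Let $0\le y\le N$, $C\omega\le t\le N$ and $\delta\le\rho\le K'$. It is likely that there are integers $x$ and $0\le\zeta\le x$ with $|x-y-tF'(\rho)|\le C\lambda t$ and
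\[
H_t(x-\zeta)\le H(y)+tF(\rho)-\rho(x-y)+\delta\zeta+C\Delta.
\]
If $q\ge0$, then by monotonicity of $H_t$ we may take $\zeta=0$.
\end{lemma}

\begin{proof}
Normalize $H(y)=\lfloor N^{3/2}\rfloor$, so that $H\ge P+2$ everywhere. Let $[x_-,M]$ be the integer window of Proposition \ref{prop:step}(b), translated by $y$. Since $F'>0$ and $\lambda$ is small, $1\le x_-\le M\le CN$. Define
\[
\Gamma(x)=H(y)+tF(\rho)-\rho(x-y)+C_1\Delta\qquad(x_-\le x\le M),
\]
and continue $\Gamma$ to the left of $x_-$ with slope $-\delta$. Put $\bar H_t=H(y)+P+S_t(\cdot-y)$. For large $C_1$, Proposition \ref{prop:step}(b) gives
\begin{equation}\label{eq:window}
\PP\big(\bar H_t\ge\Gamma\text{ on }[x_-,M]\big)\le e^{-\omega}.
\end{equation}

We shall choose a dual initial condition $G$, possibly random, with $\Gamma\le G\le\Gamma+CP$ on $[1,M]$. It will be constant on $x\le1$, and its paths in the columns $\ge M$ will be packed as densely as possible. It then has at most $n$ paths.

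It suffices to show that it is likely that $H_t<G+P$ somewhere on $[0,M]$. We may assume $H(0)\ge G(0)+P$, since $H_t(0)=H(0)$. If $H_t\ge G+P$ on $[0,M]$, then this inequality holds everywhere. So this event has probability at most
\[
2\,\E D(H_t,G)=2\,\E D(H,G_t),
\]
and we must show that the right side is small. The function $D(H,G_t)$ vanishes outside the event $\mathcal A=\{G_t(y)\le H(y)\}$. On $\mathcal A$ we have $\bar H_0\ge G_t+P$ everywhere, so
\begin{equation}\label{eq:A}
\PP(\mathcal A)\le2\,\E D(\bar H_0,G_t)=2\,\E D(\bar H_t,G).
\end{equation}
If $q\ge0$, take $G=\lceil\Gamma\rceil$ on $[1,M]$. Since $D\le1$, \eqref{eq:window} and \eqref{eq:A} give $\E D(H,G_t)\le2e^{-\omega}$, as required. For $q<0$ we need three more steps.

\emph{Step 1: a random staircase.} Put $h=\lceil P/\delta\rceil$ and $x_i=M-ih$. For $i\ge0$ with $x_i\ge1$, set
\[
G(x)=\lceil\Gamma(x_{i+1})\rceil+U_i\qquad(x_{i+1}<x\le x_i).
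\]
Extend $G$ by a constant to the left and by $0$ to the right. The $U_i$ are independent with $\PP(U_i\ge m)=\beta^m$, and are then conditioned on all being at most $P$. The constant $\beta<1$ is chosen below. The conditioning event has probability at least $\frac12$, and on it $G$ is nonincreasing.

Let $\tilde H\ge0$ be any profile, and let $|\gamma|\le1/h$. The smallest gap in the $i$-th block is $k_{x_i}$, and the dual paths sit at the points $x_i$. Hence
\[
D_\gamma(\tilde H,G)\le\prod_i\one_{k_{x_i}\ge0}\big(1+C_2|q|^{k_{x_i}}\big),
\]
where $C_2$ depends only on $q$. Write $k_{x_i}=m-U_i$. For $m\ge0$, the unconditioned mean of the $i$-th factor is at most
\[
1-\beta^{m+1}+C_2\frac{(1-\beta)\beta^{m+1}}{\beta-|q|}.
\]
This is at most $1$ when $\beta$ is close to $1$. Therefore
\begin{equation}\label{eq:two}
\E D_\gamma(\tilde H,G)\le2\qquad\text{for every profile }\tilde H\ge0\text{ and }|\gamma|\le1/h.
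\end{equation}
The left side vanishes unless $\tilde H\ge\Gamma$ on $[1,M]$. So \eqref{eq:window} and \eqref{eq:A} give $\PP(\mathcal A)\le4e^{-\omega}$.

\emph{Step 2: there are few contacts.} Now let $k_x$, $n_x$, $D$ and $D_\gamma$ refer to the pair $(H,G_t)$. Put $\gamma=1/h$ and $\Lambda=\sum_{x=1}^Mq^{2k_x}$. When $D>0$, the assumption $|b|<1$ gives
\[
\frac{D_\gamma D_{-\gamma}}{D^2}
=\prod_{x=1}^M\prod_{l\ge0}\frac{1-b^2\gamma^2q^{2(k_x+n_x+l)}}{1-\gamma^2q^{2(k_x+l)}}
\ge e^{(1-b^2)\gamma^2\Lambda}.
\]
By Proposition \ref{prop:dual}(b) and \eqref{eq:two}, $\E D_{\pm\gamma}\le4$. Consequently, with $\Lambda_0=Ch^2\log N=O(\log^3N)$,
\[
\E[D;\,\Lambda>\Lambda_0]\le4e^{-(1-b^2)\gamma^2\Lambda_0/2}\le N^{-A}.
\]

\emph{Step 3: a higher moment of $D$.} Suppose that $D>0$ and $\Lambda\le\Lambda_0$. The gaps outside $[1,M]$ are at least $P$, so
\[
\log D=-\sum_xq^{k_x}(q+q^2+\dots+q^{n_x})+O(\Lambda_0).
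\]
The profile $\tilde H=\max(H-2,G_t)$ has gaps $\max(k_x-2,0)$. At most $\Lambda_0/q^2$ sites have $k_x\le1$. The same expansion for $\tilde H$ therefore gives
\[
\log D(\tilde H,G_t)=q^{-2}\log D+O(\Lambda_0).
\]
Moreover $\tilde H$ differs from $H-2$ only at these sites, and only by $1$ or $2$. It thus belongs to a deterministic set of at most $N^{C\Lambda_0}$ profiles. Each fixed member of this set has $\E D(\tilde H,G_t)=\E D(\tilde H_t,G)\le2$ by \eqref{eq:two}. Summing over the set gives
\[
\E\big[D^{1/q^2};\,\Lambda\le\Lambda_0\big]\le N^{C\Lambda_0}.
\]
By H\"older's inequality,
\[
\E D\le N^{-A}+N^{C\Lambda_0}\,\PP(\mathcal A)^{1-q^2}.
\]
This is at most $2N^{-A}$ once the constant in $\omega=C\log^4N$ is large.
\end{proof}

Lemma \ref{lem:move} locates $x$ only within a window. To reach a prescribed point, we apply it on time intervals of geometrically decreasing length.

\begin{proposition}\label{prop:upper}
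Let $H_0$ be a profile with at most $KN$ paths, constant on $x\le0$. Let $0\le y\le N/2$ and $t\le\epsilon N$, with $\epsilon$ small. Let $v=F'(\rho)$ with $4\delta\le\rho\le K$. It is likely that there are integers $x$ and $0\le\zeta\le x$ with $|x-y-vt|\le C\omega$ and
\[
H_t(x-\zeta)\le H_0(y)+t\ell(v)+\delta\zeta+CN^{1/3}\omega^{2/3}.
\]
\end{proposition}

\begin{proof}
Use consecutive time intervals of lengths $t_k=\lfloor2^{-k}t\rfloor$, $k\ge1$, for as long as $t_k\ge C_3\omega$. Put $\lambda_k=(\omega/t_k)^{1/3}$. Starting from $y$, we move a marked point by $l_k-\zeta_k$ during the $k$-th interval. We shall arrange that $e_k=\sum_{i\le k}(l_i-vt_i)$ satisfies $|e_k|\le C\lambda_kt_k$, and that the height at the marked point increases by at most
\begin{equation}\label{eq:cost}
t_k\,\ell(l_k/t_k)+\delta\zeta_k+C\lambda_k^2t_k.
\end{equation}

In step $k$ we aim at the velocity $v_k=v-e_{k-1}/t_k=v+O(\lambda_k)$, where $e_0=0$. If $v_k=F'(\rho_k)$ with $\delta\le\rho_k\le K'$, then Lemma \ref{lem:move}, applied conditionally on the past, provides the step.

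For large $C_3$ only two other cases can occur, both with $q\ge0$. If $v_k>F'(0)$, use the lemma with density $0$ and move the resulting point to the right by $\lfloor(v_k-F'(0))t_k\rfloor$. If $I<\infty$ and $v_k<F'(I)$, use it with density $I$ and move the point to the left by $\lfloor(F'(I)-v_k)t_k\rfloor$. The height inequality of the lemma survives these moves, because $H(x)$ is nonincreasing and $H(x)+Ix$ is nondecreasing.

By Lemma \ref{lem:flux}, $\ell'$ is Lipschitz near $v$. Since $l_k/t_k=v+O(\lambda_k)$ and $\ell\ge0$, the sum of \eqref{eq:cost} over $k$ is at most
\[
t\ell(v)+\ell'(v)\,e_{\rm last}+\delta\sum_k\zeta_k+C\sum_k\lambda_k^2t_k.
\]
Here $e_{\rm last}=O(\omega)$, and the last sum is $O(t^{1/3}\omega^{2/3})$. Only $O(\omega)$ rows remain. By Lemma \ref{lem:local}(i), it is likely that they raise the height at the marked point by $O(\omega)$. Take $x=y+\sum l_k$ and $\zeta=\sum\zeta_k$.
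\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
It suffices to treat $t\le\epsilon N$. Longer times follow from a bounded number of iterations, by Lemma \ref{lem:local}(iii) and the semigroup property. By a union bound and a rotation, we may fix $t$ and the site $x_*=\lfloor N/2\rfloor$. Lemma \ref{lem:local}(iii) then replaces the cylinder by a line model with at most $KN$ paths.

The minimum in Proposition \ref{prop:lower} is attained with $y\le tF'(0)+1\le x_*$. It is therefore at least $u(x_*,t)$ when $H_0\ge u_0$. This proves (a).

For the upper bounds, let $y_*=x_*-vt$ attain the infimum \eqref{eq:HL} at $(x_*,t)$, with $v\in[F'(K),F'(4\delta)]$. Apply Proposition \ref{prop:upper} with $y=\lfloor y_*-C\omega\rfloor$, so that $x\le x_*$. Put $E=0$ in case (b). For some $0\le\zeta\le N/2$ we obtain
\begin{equation}\label{eq:last}
H_t(x_*)\le H_t(x_*-\zeta)\le u(x_*,t)+E+\delta\zeta+CN^{1/3}\omega^{2/3}.
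\end{equation}
This proves (b), where $\delta=0$. In case (c), part (a) and the bound $\partial_xu\le-1/K$ give
\[
H_t(x_*-\zeta)\ge H_t\big(x_*-\lceil\zeta/2\rceil\big)\ge u(x_*,t)+2\delta\zeta-E-CN^{1/3}\omega^{2/3}.
\]
Comparison with \eqref{eq:last} gives $\delta\zeta\le2E+CN^{1/3}\omega^{2/3}$, and (c) follows.
\end{proof}

\subsection{The Remaining Parameters}\label{sec:entropy}
When $q<0$, Theorem \ref{thm:shape} needs an upper bound without the extra assumptions of Theorem \ref{thm:rate}(c).

\begin{proposition}\label{prop:soft}
In the range \textup{(U)}, let $u_0$ be as in Theorem \ref{thm:rate}, with $H_0\le u_0$. Then $N^{-1}\sup_{x,\,t\le TN}(H_t(x)-u(x,t))_+\to0$ in probability, uniformly in $H_0$ and $u_0$.
\end{proposition}

\begin{proof}
The function $H$ is monotone in both variables and $u$ is Lipschitz. So, as above, it suffices to treat the line model at one point $(x_*,t)$ with $t\le\epsilon N$.

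Cover $[-N,N]\times[0,N]$ by $h\times h$ squares of vertices, with $h$ fixed. Cut each square into a lower left and an upper right triangle. Let $\hat H$ interpolate the corner values of $H$ linearly on each triangle. For a square, let $\varphi$ be the sum over its two triangles of $(\partial_t\hat H-F(-\partial_x\hat H))_+$. We claim that the average of $\E\varphi$ over the squares tends to $0$ when first $N\to\infty$ and then $h\to\infty$.

A square acts on its $2h$ inputs by a Markov kernel $\mathcal K$. This kernel preserves the total number $m$ of paths and the product $\nu_z$ of the laws $\pi_z$ and $\pi'_z$. It therefore preserves the conditional law $\nu^m$ of $\nu_z$ given $m$, which does not depend on $z$.

Update the squares one at a time, each after its left and lower neighbours. Follow the relative entropy, with respect to the product measure with $z=\frac12$, of the edges on the advancing staircase. It is at most $CN$ initially. By the chain rule, a square whose inputs have law $\mu$ lowers it by at least
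\[
\sum_m\mu(m)\,\mathcal E(\mu^m),\qquad
\mathcal E(\mu^m)=\mathrm{Ent}(\mu^m|\nu^m)-\mathrm{Ent}(\mu^m\mathcal K|\nu^m),
\]
where $\mu^m$ is $\mu$ conditioned on the total $m$. The average of these sums over the squares is thus $O(h^2/N)$.

If $\mathcal E(\mu^m)=0$, then $d\mu^m/d\nu^m$ takes the same value at any two inputs that have a common possible output. In (U) we have $L(i,j;i+j,0)>0$ by \eqref{eq:reset}, and $L(i,0;i-1,1)>0$ for $i\ge1$. So horizontal inputs can be absorbed in the first column, and a vertical path can be moved to the next column. These moves connect all inputs with total $m$. Hence $\mathcal E$ vanishes only at $\nu^m$. By compactness, for every $\eta>0$,
\[
\E_{\mu^m}\varphi\le\E_{\nu^m}\varphi+\eta+C_{\eta,m,h}\,\mathcal E(\mu^m).
\]

We now distinguish three ranges of $m$.
\begin{itemize}
\item If $m\le\eta h$, then $\varphi\le2\eta$.
\item If $\eta h\le m\le h/\eta$, choose $z$ so that the mean total under $\nu_z$ is $m$. The local limit theorem gives $\nu_z(m)\ge\kappa_\eta h^{-1/2}$, while $\E_{\nu_z}\varphi^2\le C_\eta/h$. Thus $\E_{\nu^m}\varphi\le C_\eta h^{-1/4}$.
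\item By Lemma \ref{lem:local}(i), $\E\varphi^2\le C$, and the average of $\E m$ over the squares is at most $Ch$. So the event $m>h/\eta$ contributes $O(\sqrt\eta)$ to the average of $\E\varphi$.
\end{itemize}
This proves the claim.

Let $y_*=x_*-vt$ attain \eqref{eq:HL}. Almost everywhere, $\partial_t\hat H+v\,\partial_x\hat H\le\ell(v)+\varphi$. Integrate along the segment from $(y_*,0)$ to $(x_*,t)$, and average over its translates to the left by at most $\eta N$. Since $H$ is monotone and $u_0$ is $K$-Lipschitz,
\[
H_t(x_*)\le u(x_*,t)+K\eta N+Ch+\frac{Ch^2}{\eta N}\sum_{\text{squares}}\varphi.
\]
Divide by $N$, and let $N\to\infty$, $h\to\infty$ and $\eta\to0$ in this order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
Interpolate $H_0$ linearly. Let $u_0^+(x)$ and $u_0^-(x)$ be its averages over $[x-\varepsilon N/2,x]$ and $[x,x+\varepsilon N/2]$. Then $u_0^-\le H_0\le u_0^+$. Both functions have the monodromy of $H_0$, and they are $K$-Lipschitz with $K=\min(I,C/\varepsilon)$. Theorem \ref{thm:rate}(a), (b) and Proposition \ref{prop:soft} give $u^--o(N)\le H\le u^++o(N)$ in probability.

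On any fixed compact set, for large $N$,
\[
N^{-1}u_0^+(Nx)\le u_0(x-\varepsilon)+\varepsilon/2,\qquad
N^{-1}u_0^-(Nx)\ge u_0(x+\varepsilon)-\varepsilon/2.
\]
Only velocities in $[0,F'(0)]$ matter in \eqref{eq:HL}, so these inequalities persist for $x\in[0,1]$ and $t\le T$.
\end{proof}

\section{Solutions to the Limit Shape Equation}

\subsection{Example 1}
For $I=J=1$ and $\varkappa=d/b>1$, the flux is $F(\rho)=\varkappa\rho/(1+(\varkappa-1)\rho)$. In terms of $\sigma=2\rho-1$ and $v=(\varkappa-1)/(\varkappa+1)$, this reads $2F-1=(\sigma+v)/(1+v\sigma)$. So \eqref{eq:burgers} is the equation of \cite{RS}, up to the orientation of the $x$ axis.

Fill one half of the cylinder and leave the other half empty. For small times the solution contains the fan
\[
u(x,t)=\frac{(\sqrt{\varkappa t}-\sqrt x)^2}{\varkappa-1},\qquad \varkappa^{-1}\le x/t\le\varkappa.
\]
By Lemma \ref{lem:local}, the model in the fan agrees, up to reflection, with the quadrant model of \cite{BCG}. There the centred height divided by $N^{1/3}$ converges to a multiple of the Tracy--Widom distribution. The exponent $1/3$ in Theorem \ref{thm:rate} therefore cannot be lowered.

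\subsection{Example 2}
Let $a=1$, $b=0$, $d=-\alpha$ and $c=dq$. Then
\[
\rho=\sum_{k\ge0}\frac{zq^k}{1-zq^k},\qquad F=\frac{\alpha z}{1+\alpha z}.
\]
For $-1<q<0$ and $0<\alpha<1/|q|$ these parameters lie in (U). By \eqref{eq:J1}, a column holding two paths is less likely to emit a path than a column holding one. So there is no order preserving coupling. Theorem \ref{thm:rate}(c) still applies to all densities bounded above and below, including those that develop shocks.

\subsection{Example 3}
In the range (U), start all $\lfloor mN\rfloor$ paths in one column. Then $u_0(x)=-m\lfloor x\rfloor$, and Theorem \ref{thm:shape} gives the limit shape
\[
u(x,t)=\min_{k\in\Z,\ k\le x}\big\{t\,\ell((x-k)/t)-mk\big\}.
\]
The column empties through a rarefaction fan, and shocks lie where the minimizing $k$ changes.

\appendix

\section{The Transfer Matrix on the Cylinder}

\begin{proof}[Proof of Lemma \ref{lem:local}]
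By \eqref{eq:L}, $L(0,m;0,m)=w_{b,d}(m)/w_{a,d}(m)$. Hence
\begin{equation}\label{eq:bd}
w_{b,d}(m)\ge0\qquad\text{for }m\le J.
\end{equation}

(i) Only $J=\infty$ needs proof. Then $w_{c,d}>0$ forces $0\le c<1$. By \eqref{eq:bd}, either $w_{b,d}$ has finite support or $0\le b<1$. So $w_{c,b}$ and $w_{b,d}$ decay exponentially, while $w_{1,d}\ge\kappa$. Lemma \ref{lem:vertex} with $\gamma=0$ and $\tau Z_1=1$ gives
\[
w_{1,d}(m)\,\E[q^{j'}]_m=\sum_{r+s=m}w_{c,b}(r)\,w_{b,d}(s)\,[q^i]_r\,[q^{i+j-r}]_s.
\]
For $k\ge0$, the number $[q^k]_m$ vanishes if $k<m$ and lies in $[\kappa,C]$ otherwise. This proves (i).

(ii) Given the vertical inputs of a row, its horizontal occupation numbers form a Markov chain with matrices $\Pi_i(j,j')=L(i,j;i+j-j',j')$. We claim that any product $\Pi$ of $m$ such matrices satisfies
\begin{equation}\label{eq:mix}
\sup_j\|\Pi(j,\cdot)-\Pi(0,\cdot)\|_1\le Ce^{-\kappa m}.
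\end{equation}
In (U), divide \eqref{eq:gf} by $W_{1,d}(\tau Z_1)$ and put $\tau Z_1=1$. Only the term $j'=0$ survives, and we get
\begin{equation}\label{eq:reset}
L(i,j;i+j,0)=\frac{(c)_i\,(bq^i)_j}{(d)_{i+j}}\ge\kappa.
\end{equation}
This implies \eqref{eq:mix}. In (F), formula \eqref{eq:mom} shows that the finitely many matrices $\Pi_i$ are triangular in the basis of functions $j\mapsto q^{kj}$, $0\le k\le J$. Their diagonal entries $q^{ik}w_{b,d}(k)/w_{a,d}(k)$ lie in $(0,1)$ for $k\ge1$. This again implies \eqref{eq:mix}.

Now couple the two copies row by row. To the right of the last disagreement in the previous rows, their vertical inputs coincide. By \eqref{eq:mix}, the two horizontal chains can be made to coalesce within a further distance whose conditional tail is exponential. An exponential moment bound for the sum of $t$ such distances gives (ii).

(iii) Put $M=\lfloor N/2\rfloor$. The weight of a row on the columns $1,\dots,M$, summed over the rest of the row, is
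\[
\Pi(j_M,j_0)\prod_{x=1}^M\Pi_{i_x}(j_{x-1},j_x),
\]
where $\Pi$ is the product of the other $N-M$ matrices. Apply (i) to the last factor of $\Pi$ and \eqref{eq:mix} to the others. This gives
\[
|\Pi(j,j_0)-\Pi(0,j_0)|\le Ce^{-\kappa N}e^{-\kappa j_0}.
\]
So the total weight of a row is $1+O(e^{-\kappa N})$, uniformly in its input. The cylinder measure therefore has density $1+O(Ne^{-\kappa N})$ with respect to the Markov chain of normalized rows. Moreover, on the columns $1,\dots,M$, each normalized row is within $O(e^{-\kappa N})$ of a row of the line model with a random left input of law $\Pi(0,\cdot)$. Now apply (ii) with $m=\lfloor N/10\rfloor$ and $\epsilon$ small.
\end{proof}

\section{Concavity of the Flux}

\begin{proof}[Proof of Lemma \ref{lem:flux}]
Put $\chi_{e,f}=\partial_z\,z\partial_z\log W_{e,f}$. Then $d\rho/dz=\chi_{a,b}$ and $F'=\chi_{c,d}/\chi_{a,b}$.

As long as $f<0$ and $f\ne e$, split off a factor using $W_{e,f}=(1-fz)W_{e,fq}$. After finitely or infinitely many steps we are left with $1$, or with $W_{e,f'}$ where $0\le f'\le e$. Expanding the logarithm of the latter gives
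\[
\chi_{e,f}(z)=\int g_s(z)\,\mu_{e,f}(ds),\qquad
g_s(z)=\begin{cases}(1-sz)^{-2},&s<0,\\[2pt]
\sum_{m\ge1}\dfrac{m^2(sz)^{m-1}}{1-q^m},&s\ge0.\end{cases}
\]
Here $\mu_{e,f}$ has an atom of mass $|s|$ at $s$ for each factor $1-sz$ split off, together with Lebesgue measure on $[f',e]$ if that part is present. In particular $\chi_{e,f}>0$.

For each admissible $z\ge0$, the function $\partial_z\log g_s(z)$ is strictly increasing in $s$. For $s<0$ it equals $2s/(1-sz)<0$. For $s\ge0$ it is nonnegative, and it increases because the series has positive coefficients. The quantity $\partial_z\log\chi_{e,f}$ is the average of this function with weight $g_s(z)\mu_{e,f}(ds)$.

By \eqref{eq:bd}, either $b>dq^k$ for all $k<J$, or $b=dq^k$ at the first $k<J$ where this inequality fails. Suppose that the first alternative holds and $J<\infty$, as is always the case in (F). Then $\mu_{c,d}$ lies strictly to the left of $\mu_{a,b}$. In all other cases we are in (U), and $\mu_{c,d}$ and $\mu_{a,b}$ are the restrictions of $\mu_{1,d}$ to $(-\infty,c)$ and to $[b,1]$, where $c<1$. Either way,
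\[
\partial_z\log\chi_{c,d}<\partial_z\log\chi_{a,b},
\]
so $F''<0$ on $[0,I)$.

It remains to treat $\rho=I$ in (F). There $1/z$ is a smooth coordinate that decreases with $\rho$, and $z^2\chi_{e,f}=\int(1/z-s)^{-2}\mu_{e,f}(ds)$. The logarithmic derivative of this expression with respect to $1/z$, at $0$, is an average of $2/s$. It is strictly larger for $(c,d)$ than for $(a,b)$. Hence $F'(I)>0$ and $F''(I)<0$.
\end{proof}

\end{document}
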